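# The Hodge conjecture and the standard conjectures for hyperkähler varieties of OG6 type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the standard conjectures for every projective hyperkähler manifold of O'Grady's six-dimensional deformation type, and the Hodge conjecture for all its powers. The cycles are Chern classes of new hyperholomorphic sheaves, built from the double cover of K3$^{[3]}$ type and its Kummer fourfold.

## 1. Introduction

The known deformation types of hyperkähler manifolds are K3$^{[n]}$, Kum$^n$, OG10 and OG6.

**Previous results.** The Lefschetz standard conjecture is known for the first three types: see Charles–Markman [CM] for K3$^{[n]}$, Hartlieb–Shah [HS] for OG10, and Foster [Fo] with Donovan–Wang–Zhang [DWZ] for Kum$^n$. The Hodge conjecture for all powers was proved for Kum$^n$ by Floccari–Fu [FF2] and Wen–Wen [WW]. For K3 surfaces it is announced in [OAI], which we do not use.

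For OG6, Soldatenkov [So] proved that the André motive is abelian, and Floccari [Fl1] treated the examples built from abelian surfaces. The best result is due to Floccari–Fu [FF1]: the Hodge conjecture holds for all powers of crepant resolutions of singular OG6 varieties. These have Picard number at least two, and lie in a countable union of divisors in the five-dimensional moduli spaces. To my knowledge, neither conjecture was known for an OG6 variety of Picard number one.

**Theorem.** *Let $X'$ be any complex projective hyperkähler manifold of OG6 type.*

1. *There is an abelian eightfold $T'$, an isogeny factor of a power of the Kuga–Satake variety, such that $H^*(X',\mathbb Q)$ is spanned by images of algebraic correspondences from powers of $T'$.*
2. *The standard conjectures hold for $X'$.*
3. *The Hodge conjecture holds for all powers of $X'\times T'$, hence for all powers of $X'$.*

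Thus the standard conjectures hold for all known deformation types, and [FF2, Conjecture 1.1] holds for OG6. Since the Mumford–Tate conjecture is known here [FFZ], the Tate conjecture follows for OG6 varieties over finitely generated fields of characteristic zero.

**Method.** Van Geemen and Rapagnetta [vGR] pull back $c_2$ of a K3$^{[3]}$-type sixfold to a Kummer fourfold fixed by a birational involution. This gives an algebraic class on an abelian fourfold $B$ that survives deformation. The quotient by the involution is birational to an OG6 variety $X$ [MRS].

We transport the same Chern class to both $B$ and $X$. On $X$ it fails to survive deformation by an explicit multiple of the square of the exceptional divisor. We construct sheaves for which this error cancels: one of rank 128 on $X\times B\times\widehat B$, and 256 of rank 4 on $X$. The latter reflect the 256 Barnes–Wall vectors of [vGR].

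The use of hyperholomorphic sheaves and spinors follows [CM, Ma1, Ma2, Ma3]. Testing stability on Lagrangian fibres is a method of O'Grady and Bottini; see [HS].

## 2. Deforming sheaves

Cohomology is rational unless indicated. Let $X$ be of OG6 type and $H=H^2(X)$, with Beauville–Bogomolov form $q(e)=(e,e)$. The Lie algebra $\mathfrak g=\mathfrak{so}(H)$ acts on $H^*(X)$ by derivations, compatibly with parallel transport. Write $I^k\subset H^k(X)$ for its invariants. By [GKLR], the odd cohomology vanishes and
$$H^4(X)=(\mathrm{Sym}^2H+I^4)\oplus W,\qquad H^6(X)=H\cdot H^4(X)\oplus I^6. \tag{1}$$
Here $W_{\mathbb C}\cong\wedge^2H_{\mathbb C}$, $\dim I^4=136$ and $\dim I^6=240$. Cup product with $H$ kills $I^6$. So $I^6$ is orthogonal to $H\cdot H^4(X)$, and is negative definite by Hodge–Riemann.

For a reflexive sheaf $F$ of rank $r$, put
$$\kappa(F)=\mathrm{ch}(F)e^{-c_1(F)/r},\qquad F^\flat=(F^{\otimes r}\otimes\det F^{-1})^{\vee\vee}.$$
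Then $c_1(F^\flat)=0$, and $\mathrm{ch}_i(F^\flat)=r^r\kappa_i(F)$ for $i=2,3$ on the locally free locus of $F$. For $i=2$ this holds globally. If $F$ is slope stable, then $F^\flat$ is polystable [BS].

Let $V$ be a finite-dimensional module, possibly zero, over the even Clifford algebra $C^+(H)$. Fix a lattice in $V$. A period, that is, an oriented positive plane $P\subset H_{\mathbb R}$, has a Weil operator $w_P\in\mathfrak g_{\mathbb R}$. It acts on $V_{\mathbb R}$ as a complex structure and defines a torus $T_P$.

A Kähler class on $X$ spans with its period $P$ a positive three-space, whose even Clifford algebra is the algebra of quaternions. A flat metric invariant under the unit quaternions therefore makes $X\times T_P$ hyperkähler. Call such structures *compatible*. Their $SU(2)$-actions on cohomology come from $\mathfrak g$.

We use Verbitsky's theorem [Ve, Claim 3.16, Theorem 3.19]; see also [Ma1, §6].

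> Let $F$ be a stable reflexive sheaf on a compact hyperkähler manifold, with $SU(2)$-invariant $c_1$ and $c_2$. Then its singular set is trianalytic. For each induced complex structure there is a stable reflexive sheaf with the same underlying smooth bundle off that set.

**Proposition 1.** *Let $F$ be reflexive on $X\times T_P$, with $c_1(F)=0$ and $\mathfrak g$-invariant $\mathrm{ch}_2(F)$. Suppose that, for each Kähler class in a nonempty open set, $F$ is polystable for some compatible structure.*

*Then $\mathrm{ch}_3(F)$ is $\mathfrak g$-invariant. Moreover, every parallel transport $H^2(X,\mathbb Z)\to H^2(X',\mathbb Z)$ extends to one carrying $\mathrm{ch}_2(F)$ and $\mathrm{ch}_3(F)$ to Chern characters of a coherent sheaf on $X'\times T_{P'}$. This extension can be chosen to depend on $F$ only through the open set.*

*Proof.* First consider one twistor line, on a manifold of complex dimension $n$. Let $\Omega$ be the curvature of an admissible Hermite–Einstein metric on $F$ [BS]. The singular set has real codimension at least six. By Federer's support theorem, the integrable forms $\mathrm{tr}\,\Omega$ and $\mathrm{tr}\,\Omega^2$ extend as closed currents. They represent the usual characteristic classes, because they do so off the singular set.

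Let $I,J,K$ be the complex structures, and let $\Omega_-$ be the $J$-anti-invariant part of $\Omega$. The pointwise Hodge–Riemann relations give
$$\mathrm{tr}\,\Omega^2\wedge(\omega_I^{n-2}-\omega_J^{n-2})=C|\Omega_-|^2\mathrm{vol},\qquad C\ne0.$$
The integral vanishes by invariance of $\mathrm{ch}_2$. So $\Omega$ is $SU(2)$-invariant, and Verbitsky's theorem applies to each stable summand. The singular set is trianalytic, hence of complex codimension at least four. Therefore $\mathrm{ch}_{\le3}$ is constant along the line.

Call $P$ *generic* if every rational class on the product killed by $w_P$ is $\mathfrak g$-invariant. At such a point all line bundles have degree zero, so polystability is independent of the compatible structure. The Kähler cone is then the positive cone. The marked manifold is determined within its component by global Torelli [Hu].

For a positive vector $a$, the elements $a\wedge c$ generate $\mathfrak g_{\mathbb R}$. Thus $\langle a,c\rangle$ is generic for very general $c$. Nearby generic planes are joined by twistor lines through generic planes:
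$$\langle a,b\rangle,\quad\langle a,c\rangle,\quad\langle c,b'\rangle,\quad\langle a',b'\rangle.$$
By connectedness, any two generic periods are joined by such a chain. Very general Kähler classes join $X$ and $X'$ to generic periods. Transport $F$ along the resulting chain. Since $\mathrm{ch}_3$ is Hodge at a generic period, it is invariant. ∎

For a subsheaf $G\subset F$ with $0<\mathrm{rk}\,G<\mathrm{rk}\,F$, put $\xi_G=\mathrm{rk}(F)c_1(G)-\mathrm{rk}(G)c_1(F)$. On a projective manifold, the function
$$s(\zeta)=\sup_G\ \xi_G\cdot\zeta \tag{2}$$
is finite on the cone of curve classes generated by products of nef classes. Indeed, $F$ embeds in a sum of copies of an ample line bundle. The function is sublinear, hence continuous on the relative interior of any convex subcone.

## 3. A special OG6 variety

Let $A$ be a genus two Jacobian with $\mathrm{End}(A)=\mathbb Z$. Embed the curve $\Theta\subset A$ by a Weierstrass point, and let $\theta$ be its class. Use the Mukai pairing $(u,u')=-\int u^\vee u'$. Put $w=(0,\theta,-1)$ and $L=w^\perp$. Then $q(w)=2$. Fix dual bases $e_i,e^i$ of $L$.

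### 3.1. The abelian fourfold

The moduli space with vector $w$ is $B=A\times J$, where $J=\mathrm{Pic}^0(\Theta)$. The point $b=(a,\xi)$ represents the line bundle $F_b=\xi$ on $\Theta+a$. Let $\mathcal F$ be the family given by the normalized Poincaré bundle, and put
$$\Phi(u)=(u,\mathrm{ch}\,\mathcal F)\in H^*(B).$$
By Riemann–Roch, the degree two term of $\Phi(u)$ restricts to $\mathrm{rk}(u)\theta$ on $J$. Multiply $\mathrm{ch}\,\mathcal F$ by $e^{-\ell}$ so that $\Phi(w)$ has no degree two term. The class $2\ell$ is integral, algebraic and trivial on $J$.

**Lemma 2.** *There are $c\in H^4(B)$ and linear maps $\omega:L\to H^2(B)$ and $\varphi:L\to H^4(B)$ such that*
$$\Phi(w)=k:=2-c+\tfrac18\mathrm{pt},\qquad \Phi(e)=\omega_e+\varphi_e-\tfrac16c\,\omega_e,$$
$$\omega_e^3=2q(e)c\,\omega_e,\quad \int c\,\omega_e^2=3q(e),\quad\int c^2=\tfrac72,\quad\int c\,\varphi_e=0,\quad\int\varphi_e^2=q(e).$$

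*Proof.* The Fourier transform [Mu] sends the sheaves $I_a(\Theta)\otimes\xi$ to the $F_b$, up to shift. We may therefore compute with $w=(1,0,-1)$ and the family $I_a\otimes\xi$ over $A\times\widehat A$.

Let $p$ be the Poincaré class. For $e\in H^2(A)$ put $\hat e=\int_Aep^2/2$. The normalizing factor is $e^{-p/2}$, and
$$\Phi(w)=2\cosh(p/2)-\mathrm{pt}_A-\mathrm{pt}_{\widehat A},$$
$$\Phi(1,0,1)=2\sinh(p/2)+\mathrm{pt}_A-\mathrm{pt}_{\widehat A},$$
$$\Phi(e)=\hat e\exp(-p/2)-e\exp(p/2).$$
Thus $c=\mathrm{pt}_A+\mathrm{pt}_{\widehat A}-p^2/4$. The identities follow by expansion, using $\int p^4=24$, $\int\hat e^2=q(e)$ and
$$ep^2=2\,\mathrm{pt}_A\hat e,\qquad \hat ep^2=2\,\mathrm{pt}_{\widehat A}e,\qquad e\hat ep=q(e)p^3/12.\qquad∎$$

On $B\times B$ consider $\mathcal K=R\mathrm{Hom}(F_b,F_z)[1]$. Let $d$ be the difference map and $\Delta=d^*\mathrm{pt}$. Homogeneity under $A\times\widehat A$ gives
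$$\mathrm{ch}\,\mathcal K=e^{\wp/2}d^*k,$$
where $\wp$ has Künneth type $(1,1)$ and vanishes on the diagonal. The even–even part of this character is also $\frac12k\otimes k+\sum\Phi(e_i)^\vee\otimes\Phi(e^i)$.

Let $\psi$ multiply $H^{2i}$ by $2^i$, so that $\mathrm{ch}\wedge^2=(\mathrm{ch}^2-\psi\,\mathrm{ch})/2$. This formula, and comparison of the $(6,2)$ components, give
$$\mathrm{ch}\wedge^2\mathcal K=e^\wp+\Delta,\qquad c(b)\wp^2=\Delta^{(6,2)}-\tfrac43\sum c\,\omega_{e_i}\otimes\omega_{e^i}. \tag{3}$$

### 3.2. The double cover

We recall the geometry from [LS, PR, MRS]. Let $K$ be the Albanese fibre of the moduli space with vector $2w$ that contains the sheaves $F_z\oplus F_{-z}$. Its singular locus is $B/\pm1$. Blowing this up gives an OG6 variety $X$.

The exceptional divisor $\Sigma$ has class $2D$. The Donaldson map gives an orthogonal decomposition
$$H^2(X,\mathbb Z)=L_{\mathbb Z}\oplus\mathbb ZD,\qquad q(D)=-2,\qquad L_{\mathbb Z}\cong U^3\oplus\langle-2\rangle.$$
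Over the points $j\in B[2]$ lie 256 disjoint Lagrangian quadrics $Q_j$, with $Q_j^2=-4$. Let $X^\circ$ be their complement. Then $H^i(X^\circ)=H^i(X)$ for $i\le4$.

The support map $X\to|2\Theta|=\mathbb P^3$ is a Lagrangian fibration, with hyperplane class $f=(0,0,-1)$. Its general fibre $X_C$ has the connected étale double cover $\mathrm{Pic}^1(C/\pm1)$. In particular, $(-1)^*$ acts trivially on $K$.

Let $M$ parametrize stable $(-1)$-equivariant sheaves whose underlying sheaf lies in $K$. It is a smooth symplectic sixfold, since these are simple objects on the Kummer K3 surface. Changing the sign of the linearization defines an involution $\iota$.

A stable sheaf has two linearizations. The sheaf $F_z\oplus F_{-z}$, for $2z\ne0$, has one. Hence $M/\iota=K\setminus B[2]$, and the fixed locus is $Z=(B\setminus B[2])/\pm1$. This is the smooth part of the double cover in [MRS, vGR]. The normal bundle of $Z$ is $\mathrm{Ext}^1(F_z,F_{-z})$. So $c_2(M)$ pulls back to $16c$, the class used in [vGR].

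Let $\beta:\widetilde M\to M$ blow up $Z$, with exceptional divisor $E$. Let $\pi:\widetilde M\to X^\circ$ be the quotient. We identify $H^*(X^\circ)$ with $H^*(\widetilde M)^\iota$, so $D=[E]$. For a class $y$ on $Z$, write $Dy$ for the Gysin image of its pullback to $E$. Then
$$H^4(X)=H^4(M)^\iota\oplus D\,H^2(B).$$
We call the second coordinate the *$Z$-component*.

For an $\iota$-linearized complex put $\Pi(\mathcal A)=(\pi_*L\beta^*\mathcal A)^\iota$. For a bundle, $\pi^*\Pi(\mathcal A)$ is the kernel of the map from $\beta^*\mathcal A$ to its anti-invariant part along $E$. Hence
$$\mathrm{ch}\,\Pi(\mathcal A)=\mathrm{ch}\,\mathcal A-(1-e^{-D})\,\mathrm{ch}(\mathcal A|_Z^-). \tag{4}$$

Let $\mathcal U$ be the possibly twisted universal sheaf on $A\times M$. Normalize its character so that
$$(w,\mathrm{ch}\,\mathcal U)=4+\alpha+\cdots,\qquad (e,\mathrm{ch}\,\mathcal U)=e+x(e)+\cdots,$$
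with $\alpha,x(e)\in H^4(M)$. Note that $e|_Z=2\omega_e$. Since $\chi(2w)=-2$, quadratic expressions in $\mathcal U$ become untwisted after tensoring with $\det R\Gamma(\mathcal U)$. We make this twist silently. It does not affect $\kappa$-classes.

For $a\in A[2]$, let $\mathrm{tr}_a$ denote the character of the invariant part minus that of the anti-invariant part of the derived fibre at $a$. Write $\mathrm{tr}_a\mathcal U=t_a+\cdots$. The rank term vanishes, and $t_a\in H^2(M)$ is $\iota$-anti-invariant. The Lefschetz formula reads
$$\mathrm{ch}\,R\mathrm{Hom}(\mathcal A,\mathcal A')^+-\mathrm{ch}\,R\mathrm{Hom}(\mathcal A,\mathcal A')^-=\tfrac14\sum_a(\mathrm{tr}_a\mathcal A)^\vee\,\mathrm{tr}_a\mathcal A'. \tag{5}$$

Write $\equiv$ for congruence modulo $I^4$. With $q_L=\sum e_ie^i$, we have $q_L\equiv D^2/2$ and $c_2(X)\equiv0$.

**Lemma 3.** *We have $c_2(M)=c_2(X)+3D^2$, $\ \alpha\equiv-\frac38D^2$, and $\sum t_a^2\equiv-16D^2$.*

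*Proof.* The cokernels of $\pi^*\Omega_X$ and $\beta^*\Omega_M$ in $\Omega_{\widetilde M}$ are $\mathcal O_E(-E)$ and $\mathcal O_E(2E)$. This gives the first formula. Also $\beta^*[Z]=-D^2$.

The invariant part of $R\mathrm{Hom}(\mathcal U,\mathcal U)$ has class $2-T_M$, so its $\mathrm{ch}_2$ is $c_2(M)$. In the anti-invariant part, the action of $A\times\widehat A$ and Serre duality split off $\mathcal O^4[-1]$. The complement is a three-term complex, exact off $Z$. It therefore resolves its top cohomology, a line bundle on $Z$, and has $\mathrm{ch}_2=[Z]$.

Riemann–Roch and (5) now give
$$q_L-4\alpha=c_2(M)+[Z],\qquad -\tfrac14\sum t_a^2=c_2(M)-[Z].\qquad∎$$

Let $\eta\in H^{2,0}(B)$ be the pullback of a symplectic form under $B\to A$.

**Lemma 4.** *Suppose a class in $H^{3,1}(X)$ has $Z$-component a nonzero multiple of $\eta$ modulo $\omega(L_{\mathbb C})$. Then its projection to $W_{\mathbb C}$ is nonzero.*

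*Proof.* Let $\sigma$ span $H^{2,0}(X)$. The $(3,1)$-part of $\mathrm{Sym}^2H+I^4$ is $\sigma H^{1,1}$, whose $Z$-components lie in $\mathbb C\omega_\sigma$. Also $\eta\notin\omega(L_{\mathbb C})$, since $\omega_\sigma$ is holomorphic symplectic while $\eta^2=0$. ∎

## 4. A family on $B$ parametrized by $X^\circ$

Put $\mathcal E=R\mathrm{Hom}(\mathcal F,\mathcal U)[1]$ on $B\times M$. Along $Z$,
$$\wedge^2\mathcal E=\wedge^2\mathcal K(b,z)\oplus\wedge^2\mathcal K(b,-z)\oplus\big(\mathcal K(b,z)\otimes\mathcal K(b,-z)\big).$$
The stabilizer acts through $\mathrm{diag}(1,-1)$ on $F_z\oplus F_{-z}$. Choose the sign of the $\iota$-linearization so that only the last summand is anti-invariant.

Let $\mathcal U'$ be the pullback of $\mathcal U$ by addition $A\times\Theta\to A$, tensored with $K_\Theta$. Then $\mathcal E_{(a,\xi)}=R\Gamma(\Theta,\xi^{-1}\otimes\mathcal U'_a)$. Tensor the two pullbacks of $\mathcal U'$ to $A\times\Theta^2\times M$. Over a sheaf with support $C$, the result is supported on
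$$\widehat S_C=\{(a,r,s):a+r\in C,\ a+s\in C\}.$$
This has dimension two, since $C$ contains only finitely many translates of $\Theta$. So the tensor product has no higher Tor and is Cohen–Macaulay.

Let $\mathcal S_M$ be the alternating part of its direct image on $A\times\Theta^{(2)}\times M$. Define
$$\nu:A\times\Theta^{(2)}\to B':=A\times A,\qquad(a,\{r,s\})\mapsto(a,r+s).$$
Let $\mathfrak F$ be $R\nu_*$, followed by the Fourier transform in the second factor and the twist by $-2\ell$. By the Künneth formula, $\mathfrak F(\mathcal S_M)$ is the normalized $\wedge^2\mathcal E$.

At $z=(a,\xi)$, restrict the summand of $\mathcal S_M$ belonging to $F_z$ to $\{a\}\times\Theta^{(2)}$. This gives a line bundle quotient. Do the same for $-z$, and pull both quotients back to $\Sigma\cap X^\circ$. We obtain a surjection $\Pi(\mathcal S_M)\to\mathcal N$. Set
$$\mathcal S=\ker\big(\Pi(\mathcal S_M)\to\mathcal N\big)\otimes\mathcal O(D),\qquad\mathcal G=\mathfrak F(\mathcal S).$$
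The source and target of the surjection are Cohen–Macaulay of codimensions two and three. Hence $\mathcal S$ is Cohen–Macaulay. It is flat over $X^\circ$, with two-dimensional Cohen–Macaulay fibres.

The transform of the quotient at $z$ is $\wedge^2R\Gamma(\Theta,\xi'^{-1}\otimes\xi\otimes K_\Theta)$, with $\xi'$ varying in $J$. This is the Koszul complex of the point $z$. Its only cohomology is the trivial line $\mathrm{Ext}^2(F_z,F_z)^{\otimes2}$, in degree two.

So $\mathfrak F(\mathcal N)$ has character $(1-e^{-2D})(\Delta_++\Delta_-)$, where $\Delta_\pm=\{b=\pm z\}$. By (3) and (4), the normalized character of $\mathcal G$ is
$$g=\mathrm{ch}\wedge^2\mathcal E+(e^D-1)(e^\wp+e^{-\wp})+(e^{-D}-1)(\Delta_++\Delta_-). \tag{6}$$
Write $g=\gamma+g_2+g_4+\cdots$ according to degree on $X^\circ$.

**Lemma 5.** *Put $\gamma_e=-2\omega_e+\frac43c\,\omega_e$ and $\gamma_D=2-2\,\mathrm{pt}$. Then:*

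1. *$\gamma=6-4c+6\,\mathrm{pt}$ and $g_2=\sum\gamma_{e_i}\otimes e^i+\gamma_D\otimes D$.*
2. *$\int_B\gamma g_4\in I^4$.*
3. *$\int_B\eta\gamma g_4$ has nonzero projection to $W_{\mathbb C}$.*

*Proof.* Put $\phi_i=\Phi(e_i)^\vee$. Up to degree four on $M$,
$$\mathrm{ch}\,\mathcal E=2k+\sum\phi_ie^i+\Big(\tfrac12k\alpha+\sum\phi_ix(e^i)\Big).$$
The first two terms of $\mathrm{ch}\wedge^2\mathcal E$ are $2k^2-\psi k$ and $\sum(2k\phi_i-\psi\phi_i)e^i$. Together with (6), this gives part 1.

Its degree four term is
$$(2+2\,\mathrm{pt})\alpha+\tfrac12\sum\phi_i\phi_je^ie^j+2\sum(k\phi_i-\psi\phi_i)x(e^i).$$
Pair this with $\gamma$. By Lemma 2 the last sum contributes zero, and $\int\gamma\phi_i\phi_j=-12(e_i,e_j)$. The result is
$$24\alpha-6q_L\equiv-12D^2.$$
The remaining degree four terms in (6) are
$$(1+\mathrm{pt})D^2+D(\wp^2-2\Delta^{(6,2)}).$$
Their pairing with $\gamma$ is $12D^2$. This proves part 2.

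The $Z$-component in part 3 is $-4\int_B\eta c\,\wp^2-12\eta$. By (3) this equals $-16\eta$ modulo $\omega(L_{\mathbb C})$. Apply Lemma 4. ∎

Let $S_x\subset B'$ be the image under $\nu$ of the support of $\mathcal S_x$. Fix a general $x_0$ and write $S_0=S_{x_0}$.

**Lemma 6.** *For general $x$, the surface $S_x$ is irreducible and $\nu_*\mathcal S_x$ is generically a line bundle on it. The set*
$$Y_x=\{t\in B':\dim S_x\cap(S_0+t)>0\}$$
*has dimension at most two for every $x$, and at most one for general $x$.*

*Proof.* Put $u=a+r$, $v=a+s$ and $a'=a+r+s$.

*Irreducibility.* For general $C$, the support of $\mathcal S_x$ is finite over the first factor $A$. Its general fibre consists of the six pairs of distinct points of $C\cap(\Theta+a)$, each with multiplicity one. So it is the image of the union $\widehat S$ of the components of $\widehat S_C$ outside $\{r=s\}$.

The map $(u,v):\widehat S\to C\times C$ is generically the pullback of the difference map $\Theta^2\to A$. Away from zero, the latter is a double cover branched along $[2]\Theta$.

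The map $(u,v,C)\mapsto u-v$ is smooth on the incidence variety where $u\ne\pm v$. So for general $C$ the branch divisor is reduced there. It is nonempty, because $C-C=A$ and $[2]C\neq[2]\Theta$. Hence $\widehat S$ is irreducible. It is not contained in $\{s=-r\}$, so $\nu$ is birational on the support.

*Projections.* Let $\sigma_A$ be a constant symplectic form on $A$. Since it vanishes on curves,
$$0=u^*\sigma_A+v^*\sigma_A=2\sigma_A(da,da')\quad\text{on }\widehat S_C.$$
Thus every subvariety of every $S_x$ is isotropic for the symplectic form $\sigma_A(da,da')$ on $B'$.

For general $x$ and integers $(m,n)\ne(0,0)$, the map $ma+na':S_x\to A$ is generically finite. Otherwise $m^2a^*\sigma_A+n^2a'^*\sigma_A=0$ on $\widehat S$. The covering involution exchanges $a$ and $a'$, so $(a+a')^*\sigma_A=0$. This is impossible, because $a+a'=u+v$ is dominant.

It follows that a general $S_x$ is not a coset of an abelian surface, and contains only countably many irreducible curves lying in such cosets.

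*Intersections.* Let $Y$ be a component of $Y_x$ of dimension at least two, and let $t\in Y$ be general. By isotropy, some positive-dimensional component of $S_x\cap(S_0+t)$ has all its tangent directions orthogonal to $T_tY$. Abelian subvarieties of $B'$ have even dimension. Hence $\dim Y=2$, and that component lies in a coset of an abelian surface. If $x$ is general, this leaves only countably many possible $t$, a contradiction. ∎

## 5. The sheaf of rank 128

Put $T=B\times\widehat B$. It acts on $D^b(B)$ by translation and tensor product. On $X^\circ\times T$ define the relative complex
$$\mathcal H_{(x,t)}=R\mathrm{Hom}_B(t\cdot\mathcal G_{x_0},\mathcal G_x)[2].$$
Its rank is $\int\gamma^2=128$.

Let $T_1=J\times\mathrm{Pic}^0(A)\subset T$. The partial Fourier transform identifies $T$ with $B'\times\widehat B'$, and $T_1$ with $\widehat B'$. The twist by $-2\ell$ preserves $T_1$, because $\ell|_J=0$. We may thus compute $\mathcal H$ on $B'$.

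The complex $R\nu_*\mathcal S_x$ is a Cohen–Macaulay sheaf away from finitely many points, and everywhere for general $x$. Two such sheaves with finite intersection have only $\mathrm{Ext}^2$. By Lemma 6, $\mathcal H$ is a vector bundle outside the preimage of a subset of $X\times T/T_1$ of codimension at least three. From now on, $\mathcal H$ denotes its reflexive extension to $X\times T$.

### 5.1. Invariance

The space $V=H_1(T)=H_1(B)\oplus H^1(B)$ acts on $H^*(B)$ by contraction and multiplication.

For $q(e)\ne0$, let $\Lambda_e$ be $q(e)/2$ times the dual Lefschetz operator of $\omega_e$. By Lemma 2, the class $c-\omega_e^2/2q(e)$ is primitive. For $e'\perp e$, so is $\omega_{e'}$, and $2q(e)c\,\omega_{e'}=3\omega_e^2\omega_{e'}$. The $\mathfrak{sl}_2$ relations give, for all $e'$,
$$\Lambda_e\omega_{e'}=2(e,e'),\quad\Lambda_ec=\tfrac32\omega_e,\quad\Lambda_e(c\,\omega_{e'})=\tfrac32\omega_e\omega_{e'},\quad\Lambda_e\mathrm{pt}=\tfrac23c\,\omega_e.$$
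The operator $\Lambda_e$ is contraction with a bivector. The last formula shows that this bivector is linear in $e$.

Put $\rho_e=\omega_e\wedge(-)+\Lambda_e$. Then
$$\rho_e\gamma=0,\qquad\rho_e\gamma_D=-\gamma_e,\qquad\rho_e\gamma_{e'}=-2(e,e')\gamma_D. \tag{7}$$
The commutator action of $\rho_e$ on $V$ has square $q(e)/2$. So $De/2\mapsto\rho_e$ makes $V$ a $C^+(H)$-module. The corresponding element $R_e\in\mathfrak g$ is given by
$$R_e(e')=(e,e')D,\qquad R_e(D)=2e.$$
These elements generate $\mathfrak g$. By (7), the operator $\rho_e\otimes1+1\otimes R_e$ kills $g_2$.

**Proposition 7.** *The class $\kappa_2(\mathcal H)$ is $\mathfrak g$-invariant. Its component in $H^2(X)\otimes H^2(T)$ is nonzero, and $T=T_P$ for the period $P$ of $X$. The component of $\mathrm{ch}_3(\mathcal H^\flat)$ in $W\otimes H^2(T)$ is nonzero.*

*Proof.* Let $\Xi\in H^1(T)\otimes V$ be the tautological element. Translation and tensor product act by the exponentials of its two summands, whose commutator lies in $H^2(T)$. Thus, on the locally free locus above and up to the exponential of a degree two class, $\mathrm{ch}\,\mathcal H$ equals
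$$\int_B(e^\Xi\gamma)^\vee g. \tag{8}$$
The symmetric pairing $\int u^\vee u'$ on $H^{\rm ev}(B)$ is $\mathfrak{so}(V)$-invariant. So (8) has no $H^2(T)$ term. It has no $H^2(X)$ term, since $\int\gamma g_2=0$. Hence (8) is $\kappa(\mathcal H)$.

The element $\Xi$ and the classes $\gamma$ and $g_2$ are invariant. This proves invariance of the components of $\kappa_2$ in $H^4(T)$ and $H^2(X)\otimes H^2(T)$. Lemma 5(2) treats $H^4(X)$. The mixed component is nonzero, because $\int\omega_e\gamma\gamma_e=48q(e)$.

Write $\sigma=e'+ie''$. The operator $w_P$ acts on $V_{\mathbb R}$ as a multiple of $[\rho_{e'},\rho_{e''}]$. On $H_1(B,\mathbb R)$ this is proportional to $\omega_{e'}^{-1}\omega_{e''}$, which is the complex structure up to sign. On $H^1(B,\mathbb R)$ it is the contragredient. So $w_P$ is plus or minus the Weil operator of $T$. The mixed component is an equivariant injection of Hodge structures $H\to H^2(T)$, which forces the plus sign.

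Finally, restrict to $X$ times a general coset of $T_1$. There the excluded set is pulled back from a subset of $X$ of codimension at least three. So (8) computes the $H^4(X)\otimes H^2(T_1)$ component of $\mathrm{ch}_3(\mathcal H^\flat)$, up to a nonzero constant. Its coefficients along $\mathrm{Pic}^0(A)$ include $\int_B\eta\gamma g_4$. Apply Lemma 5(3). ∎

### 5.2. Stability

Choose an ample class $h_0\in L$ on $K$. The class $\omega_f$ is the pullback of $\theta$ under $B\to A$, and $\omega_{h_0}|_J=(h_0,f)\theta$. After adding a multiple of $f$ to $h_0$, we may assume that $\omega_{h_0}$ is ample.

**Proposition 8.** *For a nonempty open set of Kähler classes on $X$, the sheaf $\mathcal H$ is stable for some compatible structure.*

*Proof.* Take a general $x$ and a general coset of $T_1$. There $\mathcal H$ is a sum of 128 numerically equivalent, pairwise nonisomorphic line bundles, indexed by $S_x\cap(S_0+t)$. Monodromy permutes them transitively, because $S_x\times S_0$ is irreducible. A subsheaf of equal slope on the coset is generically a partial sum. So every subsheaf of $\mathcal H$ of intermediate rank has strictly smaller slope on these cosets.

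Put $h=f+\epsilon h_0$. Give $B$ the flat metric with Kähler form $\omega_h$, and $\widehat B$ the dual metric multiplied by $q(h)$. The quaternions attached to $\langle e',e'',h\rangle$ preserve both summands of $V_{\mathbb R}$. On the first, the two additional complex structures are multiples of $\omega_{e'}^{-1}\omega_h$ and $\omega_{e''}^{-1}\omega_h$. They reverse the sign of $\omega_h$, so they preserve the metric. They then preserve the dual metric too.

By linearity of $\Lambda_h$, the Kähler class on $T$ has the form $\zeta_0+\epsilon\zeta_1$, with $\zeta_1$ ample. Letting $\epsilon\to0$ in the two metrics shows that $\zeta_0$ is pulled back from an ample class on $T/T_1$.

With $s$ as in (2), the first paragraph and integrality give $s(\mathrm{pt}_X\,\zeta_0^4\zeta_1^3)<0$. Since $\zeta_0^5=0$, sublinearity gives
$$s\big(\mathrm{pt}_X(\zeta_0+\epsilon\zeta_1)^7\big)<0$$
for small $\epsilon>0$. Fix such an $\epsilon$.

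For a Kähler class $\omega_X$ near $h$, average the metric on $T$ over the corresponding unit quaternions. Its Kähler class $\omega_T$ is near $\zeta_0+\epsilon\zeta_1$. By continuity, $s(\mathrm{pt}_X\omega_T^7)<0$. For small $\delta>0$, sublinearity now gives $s((\omega_X+\delta\omega_T)^{13})<0$. ∎

## 6. The invariant classes

**Proposition 9.** *On every projective OG6 variety, $I^4$ and $I^6$ consist of algebraic classes.*

*Proof.* **Step 1: a Hadamard matrix.** For $b\in B[2]$ choose a linearization of $F_b$, and put $\tau_b=(\mathrm{tr}_aF_b)_a\in\mathbb Z^{16}$. The dimensions of $\mathrm{Ext}^*(F_b,F_j)$ are $(1,4,1)$ for $b=j$ and $(0,2,0)$ otherwise. Formula (5) gives
$$\tau_b^2=24,\qquad\tau_b\cdot\tau_j\in\{0,\pm8\}\quad(b\ne j).$$
Define a symmetric matrix $N$, with entries $\pm1$ and diagonal $1$, by
$$(\tau_b\cdot\tau_j)^2/32=16\delta_{bj}+1+N_{bj}. \tag{9}$$

The group $\Gamma=A[2]\times\widehat A[2]$ permutes the pairs $\pm\tau_b$ transitively. It acts on coordinates by translations and characters, which generate an absolutely irreducible group. Hence
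$$\sum_b\tau_b\tau_b^t=384\,\mathrm{Id},$$
and every row of $N$ has sum 16.

The matrix (9) is a Gram matrix in $\mathrm{Sym}^2\mathbb Q^{16}$, so it has rank at most 136. Therefore $N$ has at least 120 eigenvalues equal to $-16$. The other 136 have sum $136\cdot16$ and sum of squares $136\cdot16^2$. So they all equal 16.

**Step 2: the sheaves.** Let $U_\pm$ be the two rank two eigenbundles of $\mathrm{Ext}^1(F_b,\mathcal U)$ on $M$. Their normalized first Chern classes are $\pm\lambda_b$, where
$$\lambda_b=-\tfrac18\sum_a\tau_{b,a}t_a.$$
This class is $\iota$-anti-invariant, so $\lambda_b|_Z=0$.

The involution $\iota$ exchanges $U_+$ and $U_-$. Linearize $U_+\otimes U_-$ so that its anti-invariant part along $Z$ is $\wedge^2U_+$. Let $P_b$ be the reflexive extension of $\Pi(U_+\otimes U_-)$ to $X$. The normalized character of $U_+\otimes U_-$ is self-dual. So (4) gives, through degree six on $X^\circ$,
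$$\kappa(P_b)=(3+e^{-D}+2\alpha-\lambda_b^2)\,e^{D/4}. \tag{10}$$

The group $\Gamma$ acts trivially on $H$, so it commutes with $\mathfrak g$ and acts on $W$ by scalars. It fixes $D\eta$, so these scalars are trivial by Lemma 4. Thus $\Gamma$ acts trivially on $H^4(X)/I^4$, and each $\lambda_b^2$ is congruent to the average. By Step 1 and Lemma 3,
$$\lambda_b^2\equiv\tfrac3{128}\sum t_a^2\equiv-\tfrac38D^2.$$
Therefore
$$\kappa_2(P_b)=2\alpha-\lambda_b^2+\tfrac38D^2\in I^4.$$

**Step 3: stability.** A general $C$ meets the support of $F_b$ in four points $\pm u,\pm v$. On $X_C$, the sheaf $P_b$ is, up to a common twist, the sum of four numerically equivalent line bundles:
$$\mathcal U_u\mathcal U_{-u},\qquad\mathcal U_v\mathcal U_{-v},\qquad\mathcal U_u\mathcal U_v,\qquad\mathcal U_u\mathcal U_{-v}.$$
The last two differ by the nontrivial line bundle defining the cover $\mathrm{Pic}^1(C/\pm1)\to X_C$. All other pairs are distinguished on that cover, since $C/\pm1$ is a smooth plane quartic.

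The incidence variety of triples $(C,u,v)$ is irreducible. So monodromy has two orbits, formed by the first two and the last two summands. They define saturated subsheaves $P'$ and $P''$. Every other saturated subsheaf $G$ of intermediate rank has smaller fibre slope. By the Fujiki relation, $(\xi_G,f)\le-1$ for those $G$.

On $M$, the subsheaves corresponding to $P'$ and $P''$ are orthogonal complements for the natural quadratic form on $U_+\otimes U_-$. So they have equal first Chern classes. Consequently, modulo $D$,
$$\xi_{P'}=\xi_{P''}=-2[Y],$$
where $Y$ is the effective divisor on which their sum fails to be a direct sum decomposition.

We claim that $Y\ne0$. Over smooth $C$ missing $A[2]$, each $U_\pm$ is an invertible module over the rank two algebra $R$ of $(C\cap\mathrm{supp}F_b)/\pm1$. The subsheaves $P'$ and $P''$ are $R\otimes R$-submodules. When $C$ is tangent to $\mathrm{supp}F_b$, the fibre of $R\otimes R$ is local. An invertible module over it is indecomposable, which proves the claim.

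Thus $(\xi_{P'},h_0)=(\xi_{P''},h_0)<0$. Choose a Kähler class $\omega_1$ near $h_0$. By the boundedness in (2), all $P_b$ are stable for $f+\epsilon\omega_1$ with $\epsilon$ small, and for all nearby Kähler classes. Proposition 1 therefore applies to the $P_b^\flat$, with $V=0$. In particular,
$$n_b:=4^{-4}\mathrm{ch}_3(P_b^\flat)\in I^6.$$

**Step 4: restriction to the quadrics.** The polystable equivariant sheaf over $j$ is the sum of the two linearizations of $F_j$. Its Kuranishi space is a hypersurface in $\mathbb C^4\oplus\mathbb C^4$. The leading term of its equation is the nondegenerate Serre pairing $\langle u,v\rangle$.

The normalizer $O(2)$ of the diagonal torus in $PGL_2$ acts on this space. Its torus has weights $\pm1$, and its reflections induce $\iota$. By the equivariant Morse lemma, we may take the equation to be $\langle u,v\rangle=0$.

This is the model of [MRS, §§2–3]. Locally $M$ is the punctured cone of tensors $u\otimes v$. Locally $X$ is the total space of $\mathrm{Sym}^2\mathcal R$, where $\mathcal R$ is the tautological bundle on $Q_j=LG(2,4)$. Also $D|_{Q_j}=c_1(\mathcal R)$.

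The functor $\Pi$ sends the bundles associated with the trivial, sign and standard representations of $O(2)$ to
$$\mathcal O,\qquad\mathcal O(-D),\qquad\mathcal R^\vee.$$
For the last assertion, $\widetilde M$ is a relative divisor of degree two in $\mathbb P(\mathcal R)$, and the direct image of $\mathcal O(1)$ from that divisor is $\mathcal R^\vee$.

Let $y=c_1(\mathcal O(1))$ on this punctured model. Then $t_a=\pm\tau_{j,a}y$, with a common sign. Since $\mathrm{ch}_2(\mathcal R^\vee)=0$, formula (4) gives $y^2=-D^2/2$. Removing $Q_j$ does not change $H^4$ of its neighbourhood, and $\int_{Q_j}D^3=-2$. Hence
$$D\lambda_b^2\cdot Q_j=(\tau_b\cdot\tau_j)^2/64. \tag{11}$$

For $j\ne b$, the bundle $U_+\otimes U_-$ extends over the Kuranishi space. It is locally determined by the representation at the origin. The weights are $(0,0,0,0)$ if $N_{bj}=1$, and $(1,0,0,-1)$ if $N_{bj}=-1$. Reflections have trace two.

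So near $Q_j$ the sheaf $P_b$ is $\mathcal O^3\oplus\mathcal O(-D)$ or $\mathcal O^2\oplus\mathcal R^\vee$, respectively. Using $\mathrm{ch}\,\mathcal R^\vee=2-D+D^3/12$, we obtain
$$n_b\cdot Q_j=N_{bj}/8\qquad(j\ne b). \tag{12}$$

**Step 5: the space $I^4$.** The matrix (11) has rank 136. So the differences
$$\kappa_2(P_b)-\kappa_2(P_{b'})=\lambda_{b'}^2-\lambda_b^2$$
span at least 135 dimensions. Their $\Gamma$-averages vanish, so together with $c_2(X)$ they span $I^4$. Proposition 1 makes $I^4$ algebraic on every projective deformation.

**Step 6: the space $I^6$.** The classes $Q_j$ form a basis of $\mathcal Q=\ker(H^6(X)\to H^6(X^\circ))$. Let $\mathcal Q^\pm$ be the $\pm16$-eigenspaces of $N$.

The classes $D\lambda_b^2$ vanish on $X^\circ$. By (11) they span $\mathcal Q^+$, so $\mathcal Q^+$ is orthogonal to $I^6$. In particular $n_b\cdot\sum_jQ_j=0$. With (12), this gives
$$n_b\cdot Q_j=(N-16\,\mathrm{Id})_{bj}/8\quad\text{for all }b,j.$$
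By (10), the differences $n_b-n_{b'}$ vanish on $X^\circ$. Hence they span $\mathcal Q^-$, a 120-dimensional subspace of $I^6$.

Let $D'$ generate the summand $\langle-2\rangle$ of $L_{\mathbb Z}$. Every orientation-preserving isometry of $H^2(X,\mathbb Z)$ is a monodromy operator [MR]. This includes the isometry exchanging $D$ and $D'$.

Given a projective $X'$, apply Proposition 1 to two markings differing by this exchange. Identify cohomologies by the first transport, and use primes for images under the second. Both $\mathcal Q^-$ and $\mathcal Q'^-$ are algebraic on $X'$. We show that they are orthogonal.

We have $\mathcal Q^+\subset D(I^4+\mathbb QD^2)$, and similarly with primes. A rotation sending $D$ to $-D$ and fixing $D'$ shows that $\mathcal Q^+\perp\mathcal Q'^+$. Write $Q_j=Q_j^++Q_j^-$. For fixed $i$, the integers
$$m_j=Q_j\cdot Q'_i=Q_j\cdot Q_i'^-$$
therefore satisfy $Nm=-16m$.

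The projector onto $\mathcal Q^-$ is $(16-N)/32$, so $(Q_i'^-)^2=-4\cdot\frac{15}{32}$. Bessel's inequality in the definite space $I^6$ gives
$$\sum_jm_j^2\le 16\cdot\tfrac{15}{32}=\tfrac{15}2.$$
For every $l$ we then have
$$16|m_l|\le\sum_j|m_j|\le\sum_jm_j^2<16.$$
So $m=0$. The two orthogonal 120-dimensional spaces span $I^6$. ∎

## 7. Proof of the Theorem

**Part 1.** Apply Propositions 1, 7 and 8 to $\mathcal H^\flat$. We obtain a coherent sheaf on $X'\times T'$, where $T'=T_{P'}$.

Let $h$ be ample on $X'$, and put $H_0=h^\perp$. The space $V$ is a module over the central simple algebra $C^+(H_0)$, and carries the Kuga–Satake complex structure. So $T'$ is an isogeny factor of a power of the Kuga–Satake variety. In particular it is projective, and the sheaf is algebraic.

Its classes $\mathrm{ch}_2$ and $\mathrm{ch}_3$ give algebraic, $\mathfrak g$-equivariant maps
$$H^{14}(T')\to H^2(X'),\qquad H^{14}(T')\to H^4(X').$$
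By Proposition 7 and irreducibility, the first is onto and the second projects onto $W$. Proposition 9 supplies $I^4$ and $I^6$. By (1), cup products give all cohomology in degrees at most six. Hard Lefschetz gives the rest.

**Part 2.** Let $u$ be an algebraic surjection onto $H^k(X')$ from a sum of Tate twists of cohomology groups of powers of $T'$. Those groups have polarizations whose inverses are algebraic [Kl]. Let $\mathsf s$ be the sum of these inverses.

A polarization is nondegenerate on every Hodge substructure. Hence
$$u\,\mathsf s\,u^t:H^{12-k}(X')\to H^k(X')$$
is an algebraic isomorphism. The existence of such isomorphisms is equivalent to the Lefschetz standard conjecture, which implies the others over $\mathbb C$ [Kl].

**Part 3.** Hodge classes lift along surjections of polarizable Hodge structures. By part 1, it suffices to treat powers of $T'$. We use a Tannakian argument in the spirit of [Fl2, §3].

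The standard conjectures hold for $T'$. So the algebraic classes on its powers are exactly the invariants of a reductive group $G\subset Sp(V)$ containing the Hodge group. We must prove that the two groups are equal.

Write $V_{\mathbb C}=S\otimes\mathbb C^2$, where $S$ is the eight-dimensional spin representation of $\mathrm{Spin}(H_0)$. Hodge endomorphisms and divisor classes are algebraic. So $G$ acts through $S$ and preserves its invariant symmetric form.

The class $\mathrm{ch}_2$ embeds $H$ in $H^2(T')$. Its image is $G$-stable, being the image of the algebraic composite
$$H^{14}(T')\to H^2(X')\xrightarrow{h^4}H^{10}(X')\to H^2(T').$$
The decompositions $\mathrm{Sym}^2S=\mathbf1\oplus\mathbf{35}$ and $\wedge^2S=\mathbf7\oplus\mathbf{21}$ show that $G$ normalizes the Clifford multiplications $H_{0,\mathbb C}\subset\mathrm{End}(S)$.

The resulting action on $H_0$ is by isometries. These have determinant one, since the volume element acts on $S$ as a scalar. By Schur's lemma and orthogonality, $G\subset\mathrm{Spin}(H_0)$.

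Next, $G$ fixes the Hodge classes in $C^+(H_0)\subset\mathrm{End}(V)$. As a representation of $SO(H_0)$, this algebra is $\bigoplus_{i\le3}\wedge^iH_0$. So the image $\overline G$ of $G$ lies in $SO(H_{\rm tr})$, where $H_{\rm tr}$ is the transcendental part. It fixes the Hodge classes in $\wedge^2H_{\rm tr}$ and $\wedge^3H_{\rm tr}$.

Let $\mathsf E=\mathrm{End}_{\rm Hdg}(H_{\rm tr})$. By Zarhin [Za], $\mathsf E$ is a totally real or CM field. The Hodge group is accordingly the special orthogonal or unitary group over $\mathsf E$. In the totally real case, $\dim_{\mathsf E}H_{\rm tr}\ge3$ [vG]. Since $\dim H_{\rm tr}\le7$, there are three cases.

- If $\mathsf E=\mathbb Q$, the Hodge group is already $SO(H_{\rm tr})$.
- If $\mathsf E$ is CM, it is generated by its skew-adjoint elements. These are Hodge classes in $\wedge^2H_{\rm tr}$, so $\overline G$ lies in the unitary group.
- Otherwise $\mathsf E$ is real quadratic, with two three-dimensional eigenspaces. Their volume elements are complex combinations of Hodge classes, so $\overline G_{\mathbb C}\subset SO_3\times SO_3$.

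In each case $\overline G$ is the Hodge group of $H_{\rm tr}$. The Hodge group of $T'$ surjects onto it and contains $-1$, so it is the full preimage in $\mathrm{Spin}(H_0)$. It therefore equals $G$. ∎
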